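\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs}
\usepackage[colorlinks,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\p}{\mathfrak p}
\newcommand{\V}{\mathcal V}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pr}{{\rm pr}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Dense symplectic lattices]{Dense symplectic lattices and minimal periods of principally polarized abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
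We prove that in every even dimension $n$ there is a symplectic lattice with packing density at least $cn^22^{-n}$, where $c>0$ is an absolute constant. This improves the bound of Buser and Sarnak for period lattices of principally polarized abelian varieties by a factor of order $n^2$, and shows that the density reached by Klartag for unrestricted lattices is also reached by symplectic ones. We further prove that in every dimension there is a lattice such that both it and its dual have density at least $cn^22^{-n}$.

The proof applies a parabolic minimum principle to a matrix-valued Siegel transform. As applications, we obtain new lower bounds for the symplectic Hermite constant and for the Berg\'e--Martinet constant.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation}
In their work on the Schottky problem, Buser and Sarnak \cite{BS} asked how long the shortest period of a principally polarized abelian variety of dimension $g$ can be. The period lattices of such varieties are the \emph{symplectic lattices}, that is, the lattices $\gamma\Z^{2g}$ with $\gamma\in\Sp_{2g}(\R)$. The question is therefore to estimate the symplectic Hermite constant
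$$
 \delta_{2g}=\max\{\lambda_1(\Lambda)^2 : \Lambda\subset\R^{2g}\text{ symplectic}\},
$$
where $\lambda_1(\Lambda)$ is the length of a shortest non-zero vector. This constant has since appeared in bounds for Seshadri constants \cite{Laz}, in quantum error correction \cite{HP}, and in bounds for the vanishing order of Siegel cusp forms \cite{BG}.

It is convenient to state results in terms of density. If $\Lambda\subset\R^n$ has covolume one, and $\kappa_n$ is the volume of the unit ball, then the sphere packing defined by $\Lambda$ has density
$$
 \Delta(\Lambda)=2^{-n}\kappa_n\lambda_1(\Lambda)^n.
$$
For unrestricted lattices, the Minkowski--Hlawka theorem gives $2^n\Delta\ge2$. Rogers \cite{Rog47} replaced the constant by a multiple of $n$, and Venkatesh \cite{Ven} by a multiple of $n\log\log n$ in infinitely many dimensions. Klartag \cite{Kla} then obtained $cn^2$ in all dimensions by means of a stochastically evolving ellipsoid. Cyclotomic symmetries have recently been used to gain a further unbounded factor, first along a sparse sequence of dimensions \cite{AGZ} and then in all large dimensions \cite{GGS}.

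Much less is known for symplectic lattices. Buser and Sarnak proved the analogue $2^n\Delta\ge2$ of the Minkowski--Hlawka theorem. Muetzel \cite{Mue} improved it slightly for even $g$. Autissier \cite{Aut} showed that $2^n\Delta\ge k$ can be achieved when $g$ is the value of Euler's function at $k\ge3$, which gives the order $n\log\log n$ in infinitely many dimensions. We are not aware of an improvement of the Buser--Sarnak bound by an unbounded factor that holds for all $g$.

A symplectic lattice is isometric to its dual, so a related problem is to make $\Lambda$ and $\Lambda^*$ dense at the same time. Here the classical result is the theorem of Conway and Thompson \cite[Ch.~II, \S9]{MH}, which again gives a constant multiple of $2^{-n}$.

The two problems share a difficulty. The methods of Rogers and Klartag find a large ellipsoid containing no non-zero lattice point, and then apply a linear map that turns it into a ball. That map need not be symplectic, and nothing is known about its effect on the dual lattice.

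\subsection{The main results}
We show that the order $n^22^{-n}$ can nevertheless be attained in both problems.

\begin{theorem}[Symplectic lattices]\label{mainS}
There is an absolute constant $c>0$ such that, for every even $n\ge2$, there is a symplectic lattice $\Lambda\subset\R^n$ with
$$
 \Delta(\Lambda)\ge c\,n^2\,2^{-n}.
$$
\end{theorem}

\begin{theorem}[Dual pairs]\label{mainD}
There is an absolute constant $c>0$ such that, for every $n\ge2$, there is a lattice $\Lambda\subset\R^n$ of covolume one with
$$
 \min\big(\Delta(\Lambda),\Delta(\Lambda^*)\big)\ge c\,n^2\,2^{-n}.
$$
\end{theorem}

For even $n$ the second theorem follows from the first. We prove them together; see Theorem \ref{refined}. We do not optimize $c$, and we do not obtain the additional unbounded factor known for unrestricted lattices.

\subsection{A minimum principle on the space of lattices}
We now outline the proof. We measure a vector $v$ by $y(v)=n\log|v|+{\rm const}$. The suitably normalized Laplacian of the space of lattices acts on functions of $y$ as $\partial_y^2+\partial_y$. Thus, under a random deformation of the lattice, each $y(v)$ diffuses and also drifts upward with speed one. If the diffusion of the short vectors can be suppressed without destroying the drift, then all vectors stay ahead of a barrier placed at $y=t/2$ at time $t$. Reaching $t=4\log n-O(1)$ proves the theorems.

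This general strategy is due to Klartag \cite{Kla}. He works in the linear space of all quadratic forms, where contact vectors can be frozen exactly and the gain is recorded by a single number, the determinant. In our setting the drift has to be secured for each vector separately. Suppressing the diffusion of some vectors reduces the drift of the others, by an amount that depends on their relative directions. We deal with this in two steps.
\begin{itemize}
 \item We give each primitive vector $v$ a weight $w_v$, which tends to infinity at the barrier, and form the matrix $M=\sum w_vP_v$, where $P_v$ is the orthogonal projection onto $\R v$. We damp the Laplacian according to these weights. The loss of drift is then $O(\|M\|/n)$ for every vector.
 \item The same damping bounds the fluctuations of $M$. As a result, a high Schatten norm of $M$ is almost a supersolution of a backward heat equation, and its minimum over the space of lattices can increase only slowly.
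\end{itemize}
The precise statements are Lemma \ref{damping} and Proposition \ref{minprinciple}. At time zero, second moment formulas provide a lattice for which $M$ is close to a scalar matrix. The requirement $\|M\|\ll n$ then allows $\tr M$ to have order $n^2$, and this is the source of the factor $n^2$.

Several of our tools come from other subjects. The damped covariance is modelled on the Dikin walk \cite{KN}. Part (1) of Lemma \ref{damping} is an approximate independence property of the kind used in discrepancy theory \cite{BanG}. Traces of high powers serve as potentials in Eldan's stochastic localization \cite{Eld}, and the trace inequality \eqref{traceineq} is familiar from proofs of matrix Khintchine inequalities \cite{Tro}. The arithmetic input consists of the mean value formulas of Siegel \cite{Sie}, Rogers \cite{Rog55}, and Kelmer and Yu \cite{KY}. No stochastic calculus is needed.

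\subsection{Applications}
Since $\kappa_{2g}=\pi^g/g!$, Theorem \ref{mainS} and Stirling's formula give the following.

\begin{corollary}\label{corS}
There is an absolute constant $c>0$ such that, for all $g\ge1$,
$$
 \delta_{2g}\ \ge\ \frac1\pi\big(c\,g^2\,g!\big)^{1/g}\ =\ \frac{g}{\pi e}+\frac{5\log g}{2\pi e}+O(1).
$$
\end{corollary}

The bound of \cite{BS} has $1$ in place of the coefficient $5$. In classical language, the corollary provides a point $Z=X+iY$ of the Siegel upper half space $\HH_g$ such that
$$
 {}^t(Xa+b)\,Y^{-1}(Xa+b)+{}^ta\,Ya\ \ge\ \frac1\pi\big(c\,g^2\,g!\big)^{1/g}
$$
for all non-zero $(a,b)\in\Z^g\times\Z^g$. The left side is the squared length of the period $Za+b$ of the abelian variety $\C^g/(Z\Z^g+\Z^g)$.

Next, let $\gamma_n'$ be the supremum of $\lambda_1(\Lambda)\lambda_1(\Lambda^*)$ over all lattices in $\R^n$. This is the constant introduced by Berg\'e and Martinet \cite{BM}. Theorem \ref{mainD} has the following consequence.

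\begin{corollary}\label{corD}
There is an absolute constant $c>0$ such that, for all $n\ge2$,
$$
 \gamma_n'\ \ge\ \big(c\,n^2/\kappa_n\big)^{2/n}\ =\ \frac{n}{2\pi e}+\frac{5\log n}{2\pi e}+O(1).
$$
\end{corollary}

\subsection*{Notation}
\begin{enumerate}
 \item Vectors are columns. We write $v\cdot w$ for the Euclidean inner product. For $v\ne0$ we put $\hat v=v/|v|$ and $P_v=\hat v\,{}^t\hat v$.
 \item For a matrix $S$, we write $\|S\|$ for the operator norm and $\|S\|_2$ for the Hilbert--Schmidt norm. For symmetric matrices, $S\le S'$ means that $S'-S$ is positive semidefinite.
 \item The set of primitive vectors of a lattice $\Lambda$ is $\Lambda_\pr$.
 \item For $n=2g$ we put $J=\left[\begin{smallmatrix}0&I_g\\-I_g&0\end{smallmatrix}\right]$, so that $\Sp_{2g}(\R)=\{\gamma:{}^t\gamma J\gamma=J\}$.
 \item Constants implied by $\ll$ and $O(\cdot)$ are absolute unless we say otherwise. In Sections \ref{s:lattices}--\ref{s:proof} we assume $n\ge16$.
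\end{enumerate}

\section{Spaces of lattices}\label{s:lattices}
In this section we put the two problems into a common form, and collect the properties of this set-up that the proof uses.

\subsection{The two cases}
We consider a group $G$, the space of lattices $\mathcal X=\{\gamma\Z^n:\gamma\in G\}$, and a Euclidean space $W$ on which $G$ acts. To each $\Lambda\in\mathcal X$ we attach a subset $\V(\Lambda)$ of $W$. These data are given in the following table; in Case S we have $n=2g$.
$$\renewcommand{\arraystretch}{1.4}
\begin{array}{ccccc}
\toprule
 \text{case}&G&W&\text{action of }\gamma&\V(\Lambda)\\
\midrule
 {\rm S}&\Sp_{2g}(\R)&\R^n&\gamma&\Lambda_\pr\\
 {\rm D}&\SL_n(\R)&\R^n\oplus\R^n&\diag(\gamma,{}^t\gamma^{-1})&(\Lambda_\pr\times\{0\})\cup(\{0\}\times\Lambda^*_\pr)\\
\bottomrule
\end{array}
$$
In both cases $\V(\gamma\Lambda)=\gamma\V(\Lambda)$. We call a non-zero vector of $W$ \emph{admissible} if we are in Case S, or if we are in Case D and it lies in one of the two summands.

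A lattice of covolume one is symplectic if and only if the form $v\cdot Jw$ takes integer values on it. So in both cases $\mathcal X$ is closed in the space of all lattices of covolume one. By Mahler's criterion, the subset of $\mathcal X$ defined by $\lambda_1(\Lambda)\ge\rho$ is compact for every $\rho>0$.

Define $r>0$ by $4\kappa_nr^n=1$, and for $v\neq0$ put
\begin{equation}\label{ydef}
 y(v)=n\log\frac{|v|}r=\log\big(4\kappa_n|v|^n\big).
\end{equation}
The image of Lebesgue measure on $\R^n$ under $y$ is $\frac14e^y\,dy$.

\subsection{Infinitesimal deformations}
Let $\p$ be the space of symmetric $n\times n$ matrices in the Lie algebra of $G$. In Case S it consists of the symmetric matrices that anticommute with $J$, and has dimension $g(g+1)$. In Case D it consists of the symmetric matrices of trace zero, and has dimension $(n+2)(n-1)/2$. We give it the inner product
$$
 \langle H,H'\rangle=\begin{cases}\frac12n^2\tr(HH')&\text{in Case S},\\ n(n-1)\tr(HH')&\text{in Case D}.\end{cases}
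$$
An element $H\in\p$ acts on $W$ by a symmetric operator, namely $H$ in Case S and $\diag(H,-H)$ in Case D. We use the same letter for this operator. Fix an orthonormal basis $(E_i)$ of $\p$.

\begin{lemma}\label{plemma}
For each admissible $v$ there is a unit vector $e_v\in\p$ such that the following hold.
\begin{enumerate}
 \item $\langle H,e_v\rangle=n\,(H\hat v\cdot\hat v)$ for all $H\in\p$.
 \item $\sum_iE_i^2=\frac{n+2}{2n^2}I$ as operators on $W$.
 \item For every summable family of numbers $\beta_v\ge0$ indexed by admissible vectors,
 $$
  \Big\|\sum_v\beta_ve_v^2\Big\|\le\frac4{n^2}\Big\|\sum_v\beta_vP_v\Big\|.
 $$
\end{enumerate}
\end{lemma}
\begin{proof}
In Case S put $e_v=(P_v-P_{Jv})/n$. This matrix anticommutes with $J$. Since $v\perp Jv$, we have $e_v^2=(P_v+P_{Jv})/n^2$, so $e_v$ is a unit vector. Part (1) follows from $HJ\hat v\cdot J\hat v=-H\hat v\cdot\hat v$. Part (3) follows from $P_{Jv}=JP_vJ^{-1}$.

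In Case D let $Q_v$ be the projection of $\R^n$ onto the line through the non-zero component of $v$. Put $e_v=\pm(Q_v-I/n)/(n-1)$, with the sign $+$ for the first summand and $-$ for the second. This is a unit vector satisfying (1), and as $n\times n$ matrices we have $e_v^2\le(Q_v+I/n^2)/(n-1)^2$. Write $S=\sum\beta_vP_v=\diag(S_1,S_2)$. Then $\sum\beta_vQ_v=S_1+S_2$ and $\sum\beta_v=\tr S\le2n\|S\|$. So the left side of (3) is at most $(2+2/n)\|S\|/(n-1)^2\le4\|S\|/n^2$.

It remains to prove (2). The symmetric $n\times n$ matrix $\sum E_i^2$ does not depend on the orthonormal basis, and hence commutes with $G\cap{\rm O}(n)$. This group is transitive on the unit sphere of $\R^n$, so the matrix is scalar. Its trace is $2\dim\p/n^2$ in Case S and $\dim\p/(n(n-1))$ in Case D. Both numbers equal $(n+2)/(2n)$.
\end{proof}

Let $v$ be admissible and $H\in\p$. Differentiating $|e^{sH}v|^2=e^{2sH}v\cdot v$ gives
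\begin{equation}\label{yderiv}
 \frac d{ds}\Big|_0y(e^{sH}v)=\langle H,e_v\rangle,\qquad
 \frac{d^2}{ds^2}\Big|_0y(e^{sH}v)=2n|H\hat v|^2-\frac2n\langle H,e_v\rangle^2.
\end{equation}

\subsection{Mean values}
Let $\mu$ be the $G$-invariant probability measure on $\mathcal X$. In Case D it is preserved by $\Lambda\mapsto\Lambda^*$. For a function $f$ on $\R^n$, put $\tilde f(\Lambda)=\sum_{v\in\Lambda_\pr}f(v)$.

\begin{theorem}[Siegel, Rogers, Kelmer--Yu]\label{moments}
Let $f:\R^n\to\R$ be an even, bounded, integrable Borel function. In both cases,
$$
 \int_{\mathcal X}\tilde f\,d\mu=\frac1{\zeta(n)}\int_{\R^n}f,\qquad
 \int_{\mathcal X}\Big(\tilde f-\frac1{\zeta(n)}\int_{\R^n}f\Big)^2d\mu\le4\int_{\R^n}f^2.
$$
\end{theorem}
\begin{proof}
Suppose first that $f$ has compact support. In Case D the first formula is due to Siegel \cite{Sie}, and by Rogers \cite{Rog55} the variance equals $2\zeta(n)^{-1}\int f^2$. These formulas, and the first formula in Case S, are recalled in the introduction of \cite{KY}. In Case S, Theorem 1 of \cite{KY} states that the variance equals $2\zeta(n)^{-1}\int(f^2+f\,\iota(f))$, where $\iota$ is an isometry of the space of even functions in $L^2(\R^n)$. The asserted bound follows by the Cauchy--Schwarz inequality.

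For general $f$, monotone convergence shows that $\sum_{v\in\Lambda_\pr}|f(v)|$ is integrable on $\mathcal X$. Now truncate $f$ to large balls, and use dominated convergence for the mean and Fatou's lemma for the variance.
\end{proof}

\section{The weight function}\label{s:weight}
Fix a number $T$ with $0<T\le4\log n$; it will be chosen in Section \ref{s:proof}. In this section we construct a function $m(y,t)$ on the region $0\le t\le T$, $y>t/2$. It has a singular part, which keeps vectors away from the barrier, and a regular part, which accounts for vectors that may approach the barrier later.

\subsection{Construction}
Put
$$
 \varepsilon(t)=(T+1-t)^{-2},\qquad \varphi(x)=\log(1+e^{-2x}),\qquad b(x)=(e^x-1)^{-4},
$$
where $0\le t\le T$, and where $x\in\R$ for $\varphi$ and $x>0$ for $b$. The function $\varepsilon$ is increasing, and
\begin{equation}\label{epsprops}
 (T+1)^{-2}\le\varepsilon\le1,\qquad\int_0^T\varepsilon(t)\,dt\le1.
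\end{equation}
The functions $\varphi$ and $b$ are positive, decreasing and convex, and they satisfy
\begin{equation}\label{logder}
 |\varphi'|\le2\varphi,\qquad|b'|=4(1+b^{1/4})\,b.
\end{equation}
The continuous function $\min(1,1/b)\,b''+b'/4$ tends to $-\infty$ as $x\to0$, because $b''/b\sim20x^{-2}$ and $b'/4\sim-x^{-5}$. It is $O(e^{-4x})$ as $x\to\infty$, whereas $\varphi(x)\sim e^{-2x}$. Hence there is an absolute constant $A\ge1$ such that
\begin{equation}\label{Adef}
 \min(1,1/b)\,b''+\tfrac14b'\le A\varphi\qquad\text{on }(0,\infty).
\end{equation}

For $s\ge0$ define
\begin{equation}\label{heat}
 \varphi_s(x)=\frac1{\sqrt{2\pi}}\int_\R\varphi\big(x+s+\sqrt{2s}\,\rho\big)\,e^{-\rho^2/2}\,d\rho,
\end{equation}
so that $\varphi_0=\varphi$ and $\partial_s\varphi_s=\varphi_s''+\varphi_s'$. Finally, set
$$
 h(y,t)=\int_t^T\frac{\varphi_{\tau-t}(y-\tau/2)}{\varepsilon(\tau)}\,d\tau,\qquad
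 m(y,t)=\frac{b(y-t/2)}{\varepsilon(t)}+A\,h(y,t).
$$
We indicate partial derivatives of $h$ and $m$ by subscripts. As a function of $y$, $h$ is a superposition of translates of $\varphi$ with non-negative coefficients. Therefore
\begin{equation}\label{hprops}
 h\ge0,\qquad-2h\le h_y\le0,\qquad h_{yy}\ge0.
\end{equation}
Differentiating the integral, we also get
\begin{equation}\label{hpde}
 h_t+h_{yy}+h_y=-\frac{\varphi(y-t/2)}{\varepsilon(t)}.
\end{equation}
Each of $\varphi$, $\varphi'$, $\varphi''$ is $O(e^{-2x})$ on $\R$. It follows that $m$, $m_t$, $m_y$ and $m_{yy}$ are continuous, and are $O(e^{-2y})$ as $y\to\infty$, uniformly in $t$, with a constant depending on $T$. From \eqref{epsprops}, \eqref{logder} and \eqref{hprops} we obtain
\begin{equation}\label{mprops}
 b(y-t/2)\le\varepsilon m\le m,\qquad|m_y|\le4(1+m^{1/4})\,m.
\end{equation}

\subsection{Estimates}
In the next lemma, $\sigma$ and $\theta$ will later be the diffusion coefficient and the drift of a lattice vector.

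\begin{lemma}\label{supersolution}
Let $0\le t\le T$ and $y>t/2$. Suppose that
$$
 0\le\sigma\le\min\Big(1,\frac1{\varepsilon(t)m(y,t)}\Big),\qquad\theta\ge1-\frac{\varepsilon(t)}4.
$$
Then, at the point $(y,t)$, we have $m_t+\sigma m_{yy}+\theta m_y\le\frac12\varepsilon m$.
\end{lemma}
\begin{proof}
We evaluate $b$ and $\varphi$ at $y-t/2$. By \eqref{hprops} and \eqref{hpde},
$$
 h_t+\sigma h_{yy}+\theta h_y\le h_t+h_{yy}+h_y+\frac\varepsilon4|h_y|\le-\frac\varphi\varepsilon+\frac\varepsilon2h.
$$
Next, $1/\varepsilon$ is decreasing, $\theta\ge3/4$, and $\sigma\le\min(1,1/b)$ by \eqref{mprops}. So the first summand of $m$ contributes at most
$$
 \frac1\varepsilon\Big(-\frac12b'+\sigma b''+\frac34b'\Big)\le\frac{A\varphi}\varepsilon,
$$
by \eqref{Adef}. Adding $A$ times the first inequality to the second, we get the upper bound $\frac12\varepsilon Ah\le\frac12\varepsilon m$.
\end{proof}

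\begin{lemma}\label{integrals}
Let $k(y)=h(y,0)\,e^{2y/n}$. Then $k$ is bounded on $[0,\infty)$, and
$$
 \int_0^\infty k(y)\,e^y\,dy\ll e^{T/2},\qquad\int_0^\infty k(y)^2e^y\,dy\ll n^{3/2}.
$$
\end{lemma}
\begin{proof}
Let $a=1+2/n$. By \eqref{heat},
$$
 \int_\R\varphi_\tau(y-\tau/2)\,e^{ay}\,dy=e^{(a^2-a/2)\tau}\int_\R\varphi(x)e^{ax}\,dx.
$$
The last integral is bounded uniformly for $1\le a\le9/8$. Moreover $a^2-a/2\le1/2+4/n$, and $T/n$ is bounded. So the first integral in the lemma is
$$
 \ll\int_0^T(T+1-\tau)^2e^{\tau/2}\,d\tau\ll e^{T/2}.
$$

The inequality $\log(1+z)\le\frac83z^{3/8}$ gives $\varphi(x)\le\frac83e^{-3x/4}$. Substituting this in \eqref{heat}, we find $\varphi_\tau(y-\tau/2)\le\frac83e^{3\tau/16}e^{-3y/4}$. Hence
$$
 h(y,0)\ll e^{3T/16}e^{-3y/4}\le n^{3/4}e^{-3y/4}.
$$
As $2/n\le1/8$, we get $k(y)\ll n^{3/4}e^{-5y/8}$ for $y\ge0$. This proves the remaining assertions.
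\end{proof}

\section{The minimum principle}\label{s:minimum}
\subsection{A matrix-valued Siegel transform}
Let
$$
 \Omega=\{(\Lambda,t)\in\mathcal X\times[0,T]\ :\ y(v)>t/2\text{ for all }v\in\V(\Lambda)\}.
$$
This is an open subset of $\mathcal X\times[0,T]$. For $(\Lambda,t)\in\Omega$, we define a positive definite operator on $W$ by
\begin{equation}\label{Mdef}
 M(\Lambda,t)=\frac1{r^2}\sum_{v\in\V(\Lambda)}m(y(v),t)\,v\,{}^tv=\sum_{v\in\V(\Lambda)}w_vP_v,
\end{equation}
where $w_v=m(y(v),t)\,e^{2y(v)/n}$. For fixed $n$ and $T$, the terms are $O(|v|^{2-2n})$. The same is true of their first derivatives in $t$, and of their first two derivatives along a curve $s\mapsto e^{sH}\Lambda$. So $M$ is continuous on $\Omega$, and these derivatives may be computed term by term. Since $y(v)>0$, we have
\begin{equation}\label{mM}
 m(y(v),t)\le w_v\le\|M(\Lambda,t)\|\qquad\text{for all }v\in\V(\Lambda).
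\end{equation}

Let $p$ be the even integer with $\log(2n)\le p<\log(2n)+2$, and put
$$
 F(\Lambda,t)=\big(\tr M(\Lambda,t)^p\big)^{1/p}.
$$
We have $(\dim W)^{1/p}\le e$. Therefore, using H\"older's inequality for the last estimate,
\begin{equation}\label{schatten}
 \|M\|\le F\le e\|M\|,\qquad\tr M^{p-1}\le eF^{p-1}.
\end{equation}

\begin{lemma}\label{compact}
For every $R>0$, the set $\{(\Lambda,t)\in\Omega:F(\Lambda,t)\le R\}$ is compact.
\end{lemma}
\begin{proof}
Define $x_0>0$ by $b(x_0)=R$. By \eqref{mprops}, \eqref{mM} and \eqref{schatten}, each point of the set satisfies $y(v)\ge t/2+x_0$ for all $v\in\V(\Lambda)$. By Mahler's criterion these inequalities define a compact subset of $\Omega$, and $F$ is continuous on it.
\end{proof}

\subsection{The damped Laplacian}
Fix $(\Lambda,t)\in\Omega$, and write $M=M(\Lambda,t)$ and $\varepsilon=\varepsilon(t)$. Sums over $v$ are taken over $\V(\Lambda)$. Put $\beta_v=\varepsilon w_v$, so that $\sum\beta_vP_v=\varepsilon M$. We define self-adjoint operators $B$ and $C$ on $\p$ by
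$$
 B(H)=\sum_v\beta_v\langle H,e_v\rangle e_v,\qquad C=(I+B)^{-1}.
$$
Since $B\ge0$, we have $C>0$ and $I-B\le C\le I$. We shall differentiate in the directions
$$
 H_i=C^{1/2}(E_i).
$$
In accordance with \eqref{yderiv}, put
$$
 \xi_{v,i}=\langle H_i,e_v\rangle,\qquad\sigma_v=\sum_i\xi_{v,i}^2,\qquad\theta_v=\sum_i\frac{d^2}{ds^2}\Big|_0y(e^{sH_i}v).
$$

\begin{lemma}\label{damping}
The directions $H_i$ have the following properties.
\begin{enumerate}
 \item If $a_v$ are real numbers with $\sum a_v^2/\beta_v<\infty$, then
 $$
  \sum_i\Big(\sum_va_v\xi_{v,i}\Big)^2\le\sum_v\frac{a_v^2}{\beta_v}.
 $$
 \item $\sigma_v\le\min(1,1/\beta_v)$ for all $v$.
 \item $\sum_iH_i^2\le\frac1nI$ as operators on $W$.
 \item $\theta_v\ge1-8\varepsilon\|M\|/n$ for all $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $\sum\beta_v<\infty$, the series $U=\sum a_ve_v$ converges absolutely. The left side of the inequality equals $\langle CU,U\rangle$. Put $U'=CU$. By the Cauchy--Schwarz inequality,
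$$
 \langle U',U\rangle^2=\Big(\sum_va_v\langle U',e_v\rangle\Big)^2\le\langle BU',U'\rangle\sum_v\frac{a_v^2}{\beta_v}.
$$
As $\langle BU',U'\rangle\le\langle(I+B)U',U'\rangle=\langle U,U'\rangle$, the assertion follows.

(2) We have $\sigma_v=\langle Ce_v,e_v\rangle\le1$. The other bound is the case of (1) in which only one $a_v$ is non-zero.

(3) Let $z\in W$ be a unit vector, and let $Q\ge0$ be the operator on $\p$ with $\langle QH,H\rangle=|Hz|^2$. Then $\sum_i|H_iz|^2=\tr(CQ)$. By Lemma \ref{plemma} (2), this is at most $\tr Q=(n+2)/(2n^2)\le1/n$.

(4) With the same notation, Lemma \ref{plemma} (3) gives
$$
 \tr(BQ)=\sum_v\beta_v|e_vz|^2\le\frac{4\varepsilon\|M\|}{n^2}.
$$
Since $C\ge I-B$, it follows that
$$
 \sum_i|H_iz|^2\ge\frac{n+2}{2n^2}-\frac{4\varepsilon\|M\|}{n^2}.
$$
Take $z=\hat v$. By \eqref{yderiv} and part (2),
$$
 \theta_v=2n\sum_i|H_i\hat v|^2-\frac2n\sigma_v\ge\frac{n+2}n-\frac{8\varepsilon\|M\|}n-\frac2n,
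$$
as required.
\end{proof}

\subsection{The inequality at a minimum}
We need one computation with matrices.

\begin{lemma}\label{second}
Let $H$ be a symmetric operator on $W$. Let $N(s)$ be a $C^2$ family of symmetric operators with $N(0)=M\ge0$, and let $N'$, $N''$ be its derivatives at $s=0$. Then
$$
 \frac{d^2}{ds^2}\Big|_0\tr\big(e^{sH}N(s)e^{sH}\big)^p
 \le p\tr(M^{p-1}N'')+6p^2\tr(M^pH^2)+3p^2\tr(M^{p-2}N'^2).
$$
\end{lemma}
\begin{proof}
For symmetric $S$ and integers $j,l\ge0$ we have
\begin{equation}\label{traceineq}
 \tr(M^jSM^lS)\le\tr(M^{j+l}S^2).
\end{equation}
To see this, diagonalize $M$ and use $x^jz^l+x^lz^j\le x^{j+l}+z^{j+l}$ for $x,z\ge0$.

The first two derivatives of $e^{sH}N(s)e^{sH}$ at $0$ are
\begin{align*}
 M'&=N'+HM+MH,\\
 M''&=N''+2(HN'+N'H)+H^2M+2HMH+MH^2.
\end{align*}
By \eqref{traceineq}, the left side of the asserted inequality is
\begin{align*}
 &p\tr(M^{p-1}M'')+p\sum_{j+l=p-2}\tr(M^jM'M^lM')\\
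 &\qquad\le p\tr(M^{p-1}M'')+p(p-1)\tr(M^{p-2}M'^2).
\end{align*}
Put $\alpha=\tr(M^pH^2)$ and $\nu=\tr(M^{p-2}N'^2)$. We have
$$
 \tr(M^{p-1}N'H)=\tr(M^{p-1}HN')\le\|M^{p/2}H\|_2\,\|N'M^{p/2-1}\|_2\le\tfrac12(\alpha+\nu).
$$
Together with \eqref{traceineq}, this gives $\tr(M^{p-1}M'')\le\tr(M^{p-1}N'')+6\alpha+2\nu$. Similarly,
$$
 \tr(M^{p-2}M'^2)=\|M^{p/2-1}(N'+HM+MH)\|_2^2\le3\nu+6\alpha.
$$
The lemma follows on combining these estimates.
\end{proof}

The following proposition is the central step of the proof.

\begin{proposition}\label{minprinciple}
Let $(\Lambda,t)\in\Omega$. Suppose that $F(\Lambda,t)\le n/32$ and that $F(\,\cdot\,,t)$ has a local minimum at $\Lambda$. Then, at the point $(\Lambda,t)$,
$$
 \frac{\partial F}{\partial t}<\Big(\frac{\varepsilon(t)}2+\frac{6p}n\Big)F+600\,p\,(T+1)^2\sqrt n.
$$
\end{proposition}
\begin{proof}
By \eqref{Mdef}, for small $s$ we have $M(e^{sH_i}\Lambda,t)=e^{sH_i}N_i(s)e^{sH_i}$, where
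$$
 N_i(s)=\sum_vm\big(y(e^{sH_i}v),t\big)\,e^{2y(v)/n}P_v.
$$
In the sums below, $m$ and its derivatives are evaluated at $(y(v),t)$. The derivatives of $N_i$ at $s=0$ satisfy
\begin{align}
 N_i'&=\sum_v\frac{m_y}m\,\xi_{v,i}\,w_vP_v,\label{Nfirst}\\
 \frac{\partial M}{\partial t}+\sum_iN_i''&=\sum_v\frac{m_t+\sigma_vm_{yy}+\theta_vm_y}m\,w_vP_v.\label{Nsecond}
\end{align}

We first estimate \eqref{Nsecond}. We have $\|M\|\le n/32$ by \eqref{schatten}, and $\beta_v\ge\varepsilon m$ by \eqref{mM}. So parts (2) and (4) of Lemma \ref{damping} show that $\sigma_v$ and $\theta_v$ satisfy the hypotheses of Lemma \ref{supersolution}. Hence
\begin{equation}\label{driftbound}
 \frac{\partial M}{\partial t}+\sum_iN_i''\le\frac\varepsilon2M.
\end{equation}

Next we estimate \eqref{Nfirst}. By \eqref{mM} we have $m\le n$, so $|m_y/m|\le8n^{1/4}$ by \eqref{mprops}. Let $z\in W$. Applying Lemma \ref{damping} (1) to each coordinate of the vectors $N_i'z$, we obtain
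$$
 \sum_i|N_i'z|^2\le\sum_v\Big(\frac{m_y}m\Big)^2\frac{w_v^2}{\beta_v}|P_vz|^2
 \le\frac{64\sqrt n}\varepsilon\sum_vw_v|P_vz|^2=\frac{64\sqrt n}\varepsilon\,(Mz\cdot z).
$$
In view of \eqref{epsprops}, this means that
\begin{equation}\label{varbound}
 \sum_iN_i'^2\le64(T+1)^2\sqrt n\,M.
\end{equation}

Since $\Lambda$ is a local minimum, the second derivative of $F(e^{sH_i}\Lambda,t)^p$ at $s=0$ is non-negative for each $i$. We add these second derivatives to $\partial_t(F^p)=p\tr(M^{p-1}\partial_tM)$. Lemma \ref{second}, together with \eqref{driftbound}, Lemma \ref{damping} (3) and \eqref{varbound}, then gives
$$
 pF^{p-1}\frac{\partial F}{\partial t}\le\frac{p\varepsilon}2F^p+\frac{6p^2}nF^p+192\,p^2(T+1)^2\sqrt n\,\tr M^{p-1}.
$$
Divide by $pF^{p-1}$, and use \eqref{schatten} and $192e<600$.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}
\subsection{The initial lattice}
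We now use the mean value formulas to find a starting point.

\begin{proposition}\label{initial}
There is an absolute constant $C_1\ge1$ with the following property. For every $T$ with $0<T\le4\log n$, there is a lattice $\Lambda_0\in\mathcal X$ such that $(\Lambda_0,0)\in\Omega$ and
$$
 F(\Lambda_0,0)\le C_1\Big(\frac{e^{T/2}}n+n^{3/4}\Big).
$$
\end{proposition}
\begin{proof}
Let $\Lambda$ be distributed according to $\mu$. By Theorem \ref{moments}, the expected number of pairs $\pm v$ in $\Lambda_\pr$ with $y(v)\le1$ is at most $e/8$. In Case D the same holds for $\Lambda^*$. So, outside an event of probability at most $e/4<0.7$,
\begin{equation}\label{noshort}
 y(v)>1\qquad\text{for all }v\in\V(\Lambda).
\end{equation}

Let $k$ be as in Lemma \ref{integrals}, and consider the $n\times n$ matrices
$$
 M_b=(T+1)^2\sum_{\substack{v\in\Lambda_\pr\\y(v)>1}}b(y(v))\,e^{2y(v)/n}P_v,\qquad
 M_h=\sum_{\substack{v\in\Lambda_\pr\\y(v)>0}}k(y(v))P_v.
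$$
By Theorem \ref{moments}, the mean of $\tr M_b$ is $O((T+1)^2)$, and hence is $O(n^{3/4})$. The average of $P_v$ over a sphere centered at the origin is $I/n$. So the mean of $M_h$ is the scalar matrix $\lambda I$, where
$$
 \lambda=\frac1{4n\zeta(n)}\int_0^\infty k(y)\,e^y\,dy\ll\frac{e^{T/2}}n.
$$
We apply the variance bound of Theorem \ref{moments} to each entry of $M_h$, and add the results. Since $\|P_v\|_2=1$, this gives
$$
 \int_{\mathcal X}\|M_h-\lambda I\|_2^2\,d\mu\le\int_0^\infty k(y)^2e^y\,dy\ll n^{3/2}.
$$
It follows that the mean of $\|M_b+AM_h\|$ is $O(e^{T/2}/n+n^{3/4})$. In Case D the same holds for the matrix attached in this way to $\Lambda^*$.

By Markov's inequality, there is a lattice $\Lambda_0$ satisfying \eqref{noshort} for which these one or two norms are at most ten times their means. For this lattice, $M(\Lambda_0,0)$ equals $M_b+AM_h$ in Case S. In Case D it is block diagonal, and its blocks are the two matrices just considered. The proposition now follows from \eqref{schatten}.
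\end{proof}

\subsection{Moving the barrier}
Put $c_0=1/(256\,C_1)$.

\begin{theorem}\label{refined}
There is an absolute constant $n_0$ such that, in both Case S and Case D, and for all $n\ge n_0$, there is a lattice $\Lambda\in\mathcal X$ with
$$
 \kappa_n|v|^n>\tfrac14c_0n^2\qquad\text{for all }v\in\V(\Lambda).
$$
\end{theorem}
\begin{proof}
Throughout the proof, $n$ is sufficiently large. Define $T$ by $e^{T/2}=c_0n^2$. Then $0<T\le4\log n$, and Proposition \ref{initial} gives $F(\Lambda_0,0)\le n/128$.

Let $R(t)$ be the solution on $[0,T]$ of
$$
 R'=\Big(\frac{\varepsilon(t)}2+\frac{6p}n\Big)R+600\,p\,(T+1)^2\sqrt n,\qquad R(0)=\frac n{128}.
$$
Both $p$ and $T$ are $O(\log n)$. So, by \eqref{epsprops},
$$
 R(t)\le\exp\Big(\frac12+\frac{6pT}n\Big)\Big(\frac n{128}+600\,p\,(T+1)^3\sqrt n\Big)\le\frac n{32}.
$$
Let $\mathcal T$ be the set of those $t\in[0,T]$ for which there is a lattice $\Lambda$ with $(\Lambda,t)\in\Omega$ and $F(\Lambda,t)\le R(t)$. It contains $0$, and it is compact by Lemma \ref{compact}. Let $t_0$ be its largest element. We claim that $t_0=T$.

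Suppose that $t_0<T$. By Lemma \ref{compact}, the function $F(\,\cdot\,,t_0)$ attains its minimum on the open set $\{\Lambda:(\Lambda,t_0)\in\Omega\}$, say at $\Lambda_1$. We have $F(\Lambda_1,t_0)\le R(t_0)\le n/32$. So Proposition \ref{minprinciple} gives
$$
 \frac{\partial F}{\partial t}(\Lambda_1,t_0)<R'(t_0).
$$
For $t$ slightly larger than $t_0$ we therefore have $(\Lambda_1,t)\in\Omega$ and $F(\Lambda_1,t)\le R(t)$. This contradicts the choice of $t_0$, and proves the claim.

In particular, there is a lattice $\Lambda$ with $(\Lambda,T)\in\Omega$. By \eqref{ydef}, every $v\in\V(\Lambda)$ satisfies $4\kappa_n|v|^n>e^{T/2}=c_0n^2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mainS} and \ref{mainD}]
A shortest non-zero vector of a lattice is primitive. So for $n\ge n_0$, Case S of Theorem \ref{refined} gives Theorem \ref{mainS}, and Case D gives Theorem \ref{mainD}, both with $c=c_0/4$. In the finitely many remaining dimensions we take $\Lambda=\Z^n$ and decrease $c$ if necessary.
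\end{proof}

\begin{remark}
The second moment enters only in Proposition \ref{initial}, where it shows that $M(\Lambda_0,0)$ is close to a scalar matrix. With the first moment alone one has to use $\|M\|\le\tr M$, and the same argument then gives density of order $n2^{-n}$.
\end{remark}

\end{document}
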